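\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\mA}{\mathcal A}
\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mH}{\mathcal H}
\newcommand{\mK}{\mathcal K}
\newcommand{\mP}{\mathcal P}
\newcommand{\mS}{\mathcal S}
\newcommand{\mT}{\mathcal T}
\newcommand{\mV}{\mathcal V}
\newcommand{\mW}{\mathcal W}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fu}{\mathfrak u}
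\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\diag}{\operatorname{diag}}

\title[Fourier transforms on parabolic basic affine spaces]
{Fourier transforms on the parabolic basic affine spaces of a reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct generalized Fourier transforms on $U_P\backslash G$ for all parabolic subgroups $P$ of a reductive group $G$ over an arbitrary local field. For quasi-split $G$ we normalize them by the Whittaker map and determine when this normalization characterizes them. On the basic affine space of an isotropic simple group that is not quasi-split, we prove that no such normalization exists.
\end{abstract}

\maketitle

\section{Introduction}

\subsubsection{Notation}
\begin{itemize}
\item $F$ is a local field of any characteristic and $\psi$ is a non-trivial additive character. For archimedean $F$ we take $\psi=\exp(2\pi i\operatorname{Tr}_{F/\R})$. Complex groups are regarded as real groups by restriction of scalars.

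\item $G$ is the group of $F$-points of a connected reductive group. We fix a maximal split torus $A_0$ with centralizer $M_0$ and Weyl group $W$, and a minimal parabolic subgroup $P_0=M_0U_0$. The group opposite to $U_0$ is $U^{op}$. All parabolic and Levi subgroups contain $M_0$.

\item A parabolic subgroup $P=M_PU_P$ has modular character $\delta_P$ and opposite $\bar P$. We usually write $M$ for $M_P$. The split center of $M$ is $A_M$, the set of reduced roots of $A_M$ in $U_P$ is $\Sigma(P)$, and the set of parabolic subgroups with Levi subgroup $M$ is $\mP(M)$.

\item The parabolic basic affine space is $X_P=U_P\backslash G$. We write $\mS(X_P)$ and $\mS(M)$ for the Schwartz--Bruhat spaces. Their elements are locally constant and compactly supported if $F$ is non-archimedean, and rapidly decreasing with all derivatives otherwise.

\item For standard $P,Q$, the set $W(P,Q)$ consists of those $w\in W$ that take the simple roots of $M_P$ onto those of $M_Q$. If it is not empty, $P$ and $Q$ are called associate. We have $W(P_0,P_0)=W$. For $m\in M_Q$ we put $m^w=n_w^{-1}mn_w\in M_P$. The representatives $n_w$ and all measures are fixed in \ref{ss:measures}.
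\end{itemize}

\subsection{Fourier transforms on parabolic basic affine spaces}

The group $G\times M$ acts unitarily on $L^2(X_P)$ by
$$\theta(g,m)f(x)=\delta_P^{1/2}(m)f(m^{-1}xg).$$

When $G$ is split and $P$ is a Borel subgroup, the Fourier transforms of Gelfand and Graev add an action of $W$ to $\theta$, see \cite{Ka}. Gurevich and Kazhdan \cite{GK} constructed such operators for a Borel subgroup of a simply connected quasi-split group over a non-archimedean field. They characterized them by the Whittaker map, and expected the same theorem to hold over $\R$.

Braverman and Kazhdan asked in \cite[\S1.3]{BK1} for a theory on $X_P$. For split groups over non-archimedean fields they later treated the smaller spaces $[P,P]\backslash G$ in \cite{BK2}. In \cite{BK3} they noted that Arthur's normalization of intertwining operators yields unitary isomorphisms $L^2(X_P)\simeq L^2(X_Q)$, which depend on choices.

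We address two problems:
\begin{itemize}
\item to construct Fourier transforms, preserving dense spaces of Schwartz functions, with no restriction on $F$, $G$ or $P$;
\item to find out how far their characterization by the Whittaker map extends.
\end{itemize}

\begin{Def}\label{def:family}
Let $P,Q$ run over a class of associate standard parabolic subgroups. A \emph{family of Fourier transforms} is a collection of unitary isomorphisms $\Phi_w:L^2(X_P)\to L^2(X_Q)$, $w\in W(P,Q)$, such that
\begin{itemize}
\item[(F1)] $\Phi_w\circ\theta(g,m^w)=\theta(g,m)\circ\Phi_w$ for $g\in G$ and $m\in M_Q$;
\item[(F2)] $\Phi_{w'}\Phi_w=\Phi_{w'w}$ for $w\in W(P,Q)$ and $w'\in W(Q,Q')$;
\item[(F3)] the following space is dense in $L^2(X_P)$:
$$\mS^0(X_P)=\{f\in\mS(X_P):\Phi_wf\in\mS(X_Q)\text{ for all }Q\text{ and }w\in W(P,Q)\}.$$
\end{itemize}
\end{Def}

By (F1) and (F2), the space $\mS^0(X_P)$ is stable under $G\times M$, and $\Phi_w$ maps it onto $\mS^0(X_Q)$.

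\subsubsection{Whittaker map}
A non-degenerate character of $U^{op}$ has the form $\Psi=\psi\circ\ell$. Here $\ell$ is a linear form on the quotient $\bigoplus_{\alpha\text{ simple}}\fg_{-\alpha}$ of $U^{op}$ that is non-zero on every summand. For $f\in\mS(X_P)$ put
$$\mW f(m)=\int_{U^{op}}\theta(1,m)f(u)\,\Psi^{-1}(u)\,du,\qquad m\in M.$$
For a function $\varphi$ on $M_P$ put $w\cdot\varphi(m)=\varphi(m^w)$. A family of Fourier transforms is \emph{$\Psi$-normalized} if
\begin{itemize}
\item[(F4)] $\mW(\Phi_wf)=w\cdot\mW f$ for all $w\in W(P,Q)$ and $f\in\mS^0(X_P)$.
\end{itemize}

Suppose that $G$ is quasi-split. Then $\ell$ is the sum of the coordinates given by an $F$-pinning, and we use this pinning to define $n_w$. For non-archimedean $F$, let $e_P$ be the idempotent of the Bernstein center of $M$ supported on the components that contain a $\Psi$-generic representation. It acts on $L^2(X_P)$ as an orthogonal projection preserving $\mS(X_P)$, see \ref{ss:mult}. For archimedean $F$ put $e_P=1$.

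\subsubsection{Main Theorem}

\begin{Thm}\label{main}
Let $F$ be any local field and $G$ any connected reductive group over $F$. Fix a class of associate standard parabolic subgroups.
\begin{enumerate}
\item A family of Fourier transforms exists.

\item If $G$ is quasi-split, there is a $\Psi$-normalized family such that, for $f\in e_P\mS(X_P)$ and $f'\in e_Q\mS(X_Q)$, one has $f'=\Phi_wf$ if and only if
\begin{equation}\label{graph}
\mW(\theta(g,1)f')=w\cdot\mW(\theta(g,1)f)\qquad\text{for all }g\in G.
\end{equation}

\item If $G$ is quasi-split, all $\Psi$-normalized families agree on $e_PL^2(X_P)$. The family is unique if and only if $e_P=1$ or $P=G$. In particular, it is unique whenever $F$ is archimedean, or $P$ is a Borel subgroup, or $G=GL_n$.

\item Suppose that $G$ has an isotropic almost simple factor that is not quasi-split. Then no family on $X_{P_0}$ is $\Psi$-normalized, for any non-degenerate $\Psi$ and any choice of the representatives $n_w$.
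\end{enumerate}
\end{Thm}

In the setting of \cite{GK}, part (2) shows that the operators constructed there are $\Phi_w\circ\theta(1,t_w)$, where $t_w$ is the element of order at most two that enters their action of $W$. Thus their theorem holds for every quasi-split reductive group over every local field. Among groups without anisotropic simple factors, it holds for no others.

The proof has four steps.
\begin{enumerate}
\item We introduce a commutative algebra of multipliers. Its regular elements have dense range in $L^2(X_P)$ (Section \ref{sec:dense}). After multiplication by one of them, the Radon transform preserves Schwartz functions (Section \ref{sec:radon}).
\item We factor the composition of two opposite Radon transforms in an algebra of fractional multipliers (Section \ref{sec:factors}). Over $\R$, the gamma factors are not functions of the infinitesimal character. We obtain them as square roots of polynomials in a twisting parameter. This gives part (1) (Section \ref{sec:GFT}).
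\item We translate \eqref{graph} into an identity of Jacquet integrals and adjust the operators accordingly (Section \ref{sec:qs}).
\item We show that a $\Psi$-normalized family imposes a symmetry on the Bruhat decomposition of each subgroup of rank one. Only quasi-split groups have this symmetry (Section \ref{sec:nqs}).
\end{enumerate}

\begin{Remark}
For a single induced representation, the normalizations used here go back to Langlands, Arthur \cite{A2} and Shahidi \cite{Sh1,Sh2}. The content of parts (1)--(3) is that they can be made to act on Schwartz functions, and the extent to which \eqref{graph} then determines them. Over non-archimedean fields, intertwining operators and local coefficients in families are also studied in \cite{MT} and \cite{GiK}.

We do not characterize the operators on $(1-e_P)L^2(X_P)$, or for groups that are not quasi-split. Parts (3) and (4) show that (F4) cannot do so.
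\end{Remark}

\section{On multipliers and dense subspaces}\label{sec:dense}

\subsection{Representatives and measures}\label{ss:measures}
If $G$ is quasi-split, let $R$ be its absolute root system and fix an $F$-pinning. Otherwise let $R$ be the system of non-multipliable roots of $A_0$. It is the root system of a split reductive subgroup containing $A_0$ \cite[7.2]{BT}, and we pin that subgroup. In both cases the Tits section gives representatives $n_w\in G$. They generate a finite group $\widetilde W$, and by \cite[Lemma 2.1.A]{LS}
\begin{equation}\label{tits}
n_{w'}n_w=n_{w'w}\prod_{\alpha\in R:\ \alpha>0,\ w\alpha<0,\ w'w\alpha>0}\alpha^\vee(-1).
\end{equation}
In the quasi-split case, $n_w$ takes the pinning of $M_P$ to that of $M_Q$ for $w\in W(P,Q)$. Hence it matches the restrictions of $\Psi$ to these groups.

Fix a maximal compact subgroup $K$ in good position relative to $A_0$, and put $K_M=K\cap M$. For $F=\R$ we arrange that $\widetilde W\subset K$. This is possible because the maximal compact subgroups of $N_G(A_0)$ are conjugate.

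Choose Haar measures on $G$ and on the root groups, invariantly under $\widetilde W$. Products of root groups carry the product measure and $X_P$ carries the quotient measure. The measure on $M$ is fixed by $dg=\delta_P(m)^{-1}du\,dm\,d\bar u$ on $U_PMU_{\bar P}$. We write $\|m\|\ge1$ for the usual submultiplicative norm on $M$.

\subsection{Mellin transform}
For a function $f$ on $X_P$ and $g\in G$, define a function on $M$ by
$$f^g(m)=\delta_P^{1/2}(m)f(m^{-1}g).$$
This identifies $\mS(X_P)$ with $I_P(\mS(M))$, where $I_P$ is smooth normalized induction and $M$ acts on $\mS(M)$ by left translations.

Let $\mD(M)\subset\mS(M)$ be the space of $K_M\times K_M$-finite vectors, and $\mD_P\subset\mS(X_P)$ the space of $K\times K_M$-finite vectors. For non-archimedean $F$ these inclusions are equalities. The map $f\mapsto f^1$ takes $\mD_P$ onto $\mD(M)$.

A \emph{cuspidal datum} of $M$ is a pair $(L,\sigma)$ of the following kind. For non-archimedean $F$, it is an irreducible supercuspidal representation $\sigma$ of a Levi subgroup $L\subset M$. For $F=\R$, it is an irreducible representation $\sigma$ of $L=M_0$. Unramified twists make the set of data a complex manifold. We write $\pi_\sigma=\Ind_S^M\sigma$, where $S$ is any parabolic subgroup of $M$ with Levi subgroup $L$.

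Every irreducible admissible representation of $M$ is a quotient of some $\pi_\sigma$. The representations $\pi_\sigma$ and $I_P(\pi_\sigma)$ are irreducible for $\sigma$ in general position, that is, outside countably many proper analytic subsets.

For $\pi=\pi_\sigma$ and a $K_M$-finite vector $v\in\pi$, the \emph{Mellin transform} of $f\in\mS(X_P)$ is
$$f_{\pi,v}\in I_P(\pi),\qquad f_{\pi,v}(g)=\pi(f^g)v.$$
It is holomorphic in $\sigma$. A function is determined by its Mellin transforms.

\subsection{Multipliers}\label{ss:mult}
For non-archimedean $F$, let $\mZ_M$ be the Bernstein center of $M$. It is the algebra of conjugation invariant polynomial functions of cuspidal data \cite{Be1}.

For $F=\R$, let $\fh$ be the real span of the cocharacters of a maximal torus of $M_0$. Infinitesimal characters are represented by points $\nu\in\fh_\C^*$. Fix an invariant form $(\cdot,\cdot)$ on $\fg$ that is positive definite on $\fh$. Let $\mA_M$ be the algebra of entire functions on $\fh_\C^*$ that are invariant under the absolute Weyl group of $M$ and grow at most exponentially on each vertical strip. It contains the center $Z(\fm)$ of $U(\fm)$. Let $\mZ_M\subset\mA_M$ be the ideal of functions that decay faster than every exponential on each vertical strip. It contains $e^{(\nu,\nu)}$.

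In both cases $z\in\mZ_M$ has a value $z(\pi)$ on each irreducible $\pi$, and a value $z(\sigma)$ on each $\pi_\sigma$.

\begin{Lem}\label{multiplier}
For $z\in\mZ_M$ and $\phi\in\mD(M)$ there is a unique $z\phi\in\mD(M)$ such that $\pi(z\phi)=z(\pi)\pi(\phi)$ for all these representations.
\end{Lem}

\begin{proof}
Only existence for $F=\R$ needs proof; compare \cite{BLZZ}. Let $|m|$ be the length of the Cartan projection of $m$. Arthur's multiplier theorem \cite[III.4.2]{A1} gives the assertion for compactly supported $\phi$ and for $z(\nu)=\int_\fh\gamma(H)e^{\nu(H)}dH$, where $\gamma$ is a compactly supported Weyl invariant distribution. Moreover, if $\phi$ is supported in $|m|\le a$ and $\gamma$ in $|H|\le b$, then $z\phi$ is supported in $|m|\le a+b$.

By a shift of contour, a general $z\in\mZ_M$ comes from a function $\gamma$ that decays faster than every exponential. Let $z_k$ come from the restriction of $\gamma$ to $k\le|H|<k+1$. Using a $K_M$-biinvariant partition of unity with bounded derivatives, write $\phi=\sum_i\phi_i$ with $\phi_i$ supported in $i-2\le|m|\le i+2$.

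The tempered representations containing one of the $K_M$-types of $\phi$ have infinitesimal characters in a fixed vertical strip. For left invariant $D$ and every $N$, the Plancherel theorem therefore gives
$$\|D(z_k\phi_i)\|_2\le Ce^{-Nk}\|D\phi_i\|_2\le C'e^{-N(i+k)}.$$
The function $z_k\phi_i$ is supported in $|m|\le i+k+3$. By the Sobolev lemma, $\sum_{i,k}z_k\phi_i$ converges in $\mS(M)$. Its sum is $z\phi$.
\end{proof}

We let $\mZ_M$ act on $\mD_P$ by $(zf)^k=z(f^k)$ for $k\in K$. Then $(zf)_{\pi,v}=z(\pi)f_{\pi,v}$.

An element $z$ of $\mZ_M$ or $\mA_M$ is called \emph{regular} if, for every $\sigma$, the function $\xi\mapsto z(\sigma\otimes\xi)$ on the unramified characters of $M$ is not identically zero. Products of regular elements are regular.

\begin{Prop}\label{dense}
Every $z\in\mZ_M$ extends to a bounded operator on each $K\times K_M$-isotypic subspace of $L^2(X_P)$. If $z$ is regular, this operator is injective and has dense range. In particular $z\mD_P$ is dense in $L^2(X_P)$.
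\end{Prop}

\begin{proof}
Up to a constant, $\|f\|^2=\int_K\|f^k\|^2_{L^2(M)}dk$. In the Plancherel decomposition of $L^2(M)$, the element $z$ acts as multiplication by $z(\pi)$. This function is bounded on the tempered representations with a given $K_M$-type. So $z$ extends to a bounded normal operator on each isotypic subspace.

The Plancherel measure is invariant under unitary unramified twists. If $z$ is regular, Fubini's theorem shows that its zero set has measure zero. The operator is then injective, and an injective normal operator has dense range.
\end{proof}

\subsection{Symbols}
Let $P,Q\in\mP(M)$, and let $A(\pi):I_P(\pi)\to I_Q(\pi)$, $\pi=\pi_\sigma$, be intertwining operators that are meromorphic in $\sigma$. For $f\in\mD_P$ and $f'\in\mD_Q$ we write $f'=Af$ if
$$f'_{\pi,v}=A(\pi)f_{\pi,v}$$
wherever $A$ is holomorphic. A \emph{denominator} of $A$ is a regular $z\in\mZ_M$ such that $Af$ exists for all $f\in z\mD_P$. If two families have denominators $z$ and $z'$, then $zz'$ is a denominator of their sum or composition.

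Let $\mK_M$ be the algebra of scalar meromorphic functions $c(\sigma)$ that have a denominator. The condition means that $zc$ is a multiplier of $\mD(M)$, because $f\mapsto f^1$ is onto. So $\mK_M$ does not depend on $P$, and it is stable under twists by unramified characters of $M$. The regular elements of $\mZ_M$ are units of $\mK_M$. For $F=\R$, multiplication by $e^{(\nu,\nu)}$ shows that all elements of $\mA_M$ lie in $\mK_M$ and that the regular ones are units.

A bounded operator $\mathbf A:L^2(X_P)\to L^2(X_Q)$ \emph{has symbol} $A$ if it agrees with $A$ on $z\mD_P$ for some denominator $z$. By Proposition \ref{dense}, the symbol determines the operator. Symbols multiply under composition.

\begin{Lem}\label{symbols}
\begin{enumerate}
\item If $\mathbf A$ has symbol $A$, then it commutes with $G\times M$. For $f\in\mD_P$ and $f'\in\mD_Q$, one has $f'=\mathbf Af$ if and only if $f'=Af$.
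\item Let $A,A'$ be mutually inverse families with a common denominator $z$. Assume that $\la Af,f'\ra=\la f,A'f'\ra$ for $f\in z\mD_P$ and $f'\in z\mD_Q$. Then $A$ is the symbol of a unitary isomorphism.
\item If $c,c'\in\mK_M$ are complex conjugate on unitary data, then $\la cf,f'\ra=\la f,c'f'\ra$ whenever both sides are defined.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) On $z\mD_P$, the family $A$ commutes with $\mZ_M$ and with convolution by functions in $C_c^\infty(G\times M)$ that are $K\times K_M$-finite on both sides. By density, $\mathbf A$ commutes with $G\times M$, and with $\mZ_M$ on finite vectors. Since $z$ is injective, each of the two equalities is equivalent to $zf'=A(zf)$.

(2) For $f\in z^2\mD_P$ we have $Af\in z\mD_Q$, so $\|Af\|^2=\la f,A'Af\ra=\|f\|^2$. The image of $z^2\mD_P$ contains $AA'(z^3\mD_Q)=z^3\mD_Q$. Both spaces are dense.

(3) It suffices to consider $\phi,\phi'\in\mD(M)$. Put $\phi^*(m)=\overline{\phi(m^{-1})}$. The functions $(c\phi)*\phi'^*$ and $\phi*(c'\phi')^*$ act identically on $\pi_\sigma$ for unitary $\sigma$, hence for all $\sigma$. So they are equal. Evaluate them at $1$.
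\end{proof}

In particular, a unit of $\mK_M$ that has absolute value one on unitary data is the symbol of a unitary operator.

\section{The Radon transform}\label{sec:radon}

\subsection{Intertwining operators}
For $P,Q\in\mP(M)$ and $f\in\mS(X_P)$, put
$$R_{Q|P}f(x)=\int_{U_Q\cap U_{\bar P}}f(ux)\,du,\qquad x\in X_Q.$$
This map commutes with $G\times M$. For $f'\in\mS(X_Q)$ we have
\begin{equation}\label{adjoint}
\la R_{Q|P}f,f'\ra=\la f,R_{P|Q}f'\ra,
\end{equation}
since both sides equal the integral of $f\overline{f'}$ over $(U_P\cap U_Q)\backslash G$.

The same integral, continued meromorphically, defines $J_{Q|P}(\pi):I_P(\pi)\to I_Q(\pi)$. We recall its standard properties from \cite[\S\S1--2]{A2}, \cite{VW} and \cite[IV]{Wa}.

Let $(L,\sigma)$ be a cuspidal datum and $\alpha$ a reduced root of $A_L$. Let $L_\alpha$ be the corresponding Levi subgroup in which $L$ is maximal. The composition of the two opposite intertwining operators for $L_\alpha$ is a scalar $j_\alpha(\sigma)=j_{-\alpha}(\sigma)$. It is meromorphic, not identically zero on any component, and non-negative on unitary data. It satisfies $j_{w\alpha}(w\sigma)=j_\alpha(\sigma)$, and it is rational if $F$ is non-archimedean.

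For a reduced root $\beta$ of $A_M$, write $\alpha\mid\beta$ if the restriction of $\alpha$ to $A_M$ is a positive multiple of $\beta$. Put $j_\beta=\prod_{\alpha\mid\beta}j_\alpha$. Induction in stages and the product formula give, on $I_P(\pi_\sigma)$,
\begin{equation}\label{product}
J_{P''|P'}J_{P'|P}=J_{P''|P}\prod_{\beta\in\Sigma(P)\cap\Sigma(\bar P')\cap\Sigma(P'')}j_\beta .
\end{equation}

\begin{Prop}\label{radon}
Let $P,Q\in\mP(M)$ be adjacent. There is a regular $z\in\mZ_M$ such that, for every $f\in z\mD_P$, the function $R_{Q|P}f$ lies in $\mD_Q$ and equals $J_{Q|P}f$. In particular $j_\beta\in\mK_M$ for all $\beta$.
\end{Prop}

The proof takes up the rest of the section. Let $M'$ be the Levi subgroup of the parabolic subgroup generated by $P$ and $Q$. The Radon transform acts along the cosets $M'k$, $k\in K$. So we may replace $G$ by $M'$ and assume that $Q=\bar P$. Write $R=R_{\bar P|P}$ and $\delta=\delta_P$.

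For $u\in U_{\bar P}$ choose $a(u)\in M$ with $u\in U_Pa(u)K$. We use the standard facts that $\delta(a(u))$ is bounded and integrable, and that $\|a(u)\|\le C\delta(a(u))^{-c}$ for some $c>0$. For $k\in K$ we have $f^{uk}(m)=\delta(a(u))^{1/2}f^{k'}(a(u)^{-1}m)$ with $k'\in K$. Hence for $f\in\mS(X_P)$
\begin{equation}\label{estimate}
\int_{U_{\bar P}}|f^{uk}(m)|\,du\le C\,\|m\|^{-N}\delta(m)^{-t}\qquad(N\ge0,\ t\ge cN+1).
\end{equation}

Suppose that $Rf\in\mD_{\bar P}$. By \eqref{estimate} and Fubini's theorem, $(Rf)_{\pi,v}=J_{\bar P|P}(\pi)f_{\pi,v}$ once $\pi$ is twisted by a large power of $\delta$. Analytic continuation gives $Rf=J_{\bar P|P}f$. It remains to find a regular $z$ with $R(z\mD_P)\subset\mD_{\bar P}$.

\subsection{$F$ non-archimedean}
We use the method of \cite[IV.1]{Wa} and \cite{MT}. The map $\rho:f\mapsto(Rf)^1$ factors through the normalized Jacquet module $Y$ of $I_P(\mS(M))$ with respect to $\bar P$. The algebra $\mZ_M$ acts on $Y$ in two commuting ways: through $\mS(M)$, and through the $M$-module structure of $Y$. The map $\rho$ turns these into right and left convolution by the same central distribution, and the two convolutions agree.

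By the geometric lemma \cite[2.12]{BZ}, $Y$ has a filtration indexed by the double cosets $Pw\bar P$. The open coset gives a submodule $Y_1$ with $\rho(Y_1)\subset\mS(M)$. The subquotient indexed by $w$ is induced from a Jacquet module of $\mS(M)$ with Levi subgroup $M_w=M\cap wMw^{-1}$. An element $a\in A_M$ acts on it through the action of $waw^{-1}$ on that Jacquet module.

Let $W_M$ be the Weyl group of $M$. Choose $a\in A_M$ whose image $H$ in $X_*(A_0)\otimes\R$ has stabilizer $W_M$. Let $\omega_\sigma$ be the central character of $\sigma$, and put
$$p(T)(L,\sigma)=\prod_{w\notin W_M,\ waw^{-1}\in A_L}\bigl(T-\omega_\sigma(waw^{-1})\bigr).$$
This is a polynomial with coefficients in $\mZ_M$. On Jacquet modules, $\mZ_M$ acts through the natural map $\mZ_M\to\mZ_{M_w}$ \cite[2.4]{BDK}. For $w\notin W_M$, the element $p(waw^{-1})\in\mZ_{M_w}$ vanishes on every cuspidal datum, so it is zero.

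Let the coefficients of $p$ act on $Y$ in the first way, and $a$ in the second. Then $p(a)^{|W|}Y\subset Y_1$. Applying $\rho$, we obtain $R(z\mD_P)\subset\mD_{\bar P}$ for
$$z(L,\sigma)=\prod_{w\notin W_M,\ waw^{-1}\in A_L}\bigl(\omega_\sigma(a)-\omega_\sigma(waw^{-1})\bigr)^{|W|}.$$
For $w\notin W_M$, the vector $wH$ differs from $H$ and has the same length. So its orthogonal projection to $X_*(A_M)\otimes\R$ differs from $H$. Hence $a$ and $waw^{-1}$ are separated by unramified characters of $M$, and $z$ is regular.

\subsection{$F=\R$}
We tensor with a finite-dimensional representation, following the idea of Vogan and Wallach \cite{VW}.

Let $\mE_n$ be the space of smooth functions of $(k,m)\in K\times M$ all of whose derivatives with respect to left translations are
$$O\bigl(\|m\|^{-N}\delta(m)^{n-t}\bigr)\qquad\text{for all }N\ge0,\ t\ge cN+1.$$
We identify a function $h$ on $X_{\bar P}$ with $h^k(m)$. Then $R\mS(X_P)\subset\mE_0$ by \eqref{estimate}. A function on $X_{\bar P}$ that lies in every $\mE_n$ belongs to $\mS(X_{\bar P})$.

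Put $d=\dim\fu_P$ and $V=\bigwedge^d\fg$. Let $v_0$ span $\bigwedge^d\fu_P$, and let $\chi$ be the character of $M$ on $v_0$, so that $|\chi|=\delta$. Grade $V=\bigoplus V_j$ by the value $j=(\chi,\mu)$ on weights $\mu$. The top piece is $\R v_0$, and $\fu_{\bar P}$ lowers the degree. For the weights $\mu\ne\chi$, counted with multiplicity, put
$$l_\mu(\nu)=(\nu+\chi,\nu+\chi)-(\nu+\mu,\nu+\mu),\qquad B=\prod_{\mu\ne\chi}l_\mu\in Z(\fm).$$
For $b\in Z(\fm)$ put $b^+(\nu)=b(\nu+\chi)$. Then $\chi\cdot b\phi=b^+(\chi\phi)$ for $\phi\in C^\infty(M)$.

\begin{Lem}\label{step}
If $b\in Z(\fm)$ and $bR\mS(X_P)\subset\mE_n$, then $Bb^+R\mS(X_P)\subset\mE_{n+1}$.
\end{Lem}

\begin{proof}
For $f\in\mS(X_P)$, consider the $V$-valued Schwartz function $\tilde f(x)=f(x)\,x^{-1}v_0$. Put
$$H(g)=g\cdot(R\tilde f)^g=\int_{U_{\bar P}}\chi f^{ug}\otimes u^{-1}v_0\,du.$$
Then $H\in I_{\bar P}(C^\infty(M)\otimes V)$. Let $H_j$ be its components. The top component is $\chi\cdot Rf$, and $b^+$ takes it into $\mE_{n+1}$ by hypothesis.

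Normalize the Casimir element $\Omega$ of $\fg$ to have Harish-Chandra image $\omega(\nu)=(\nu,\nu)$. It acts on $\mS(X_P)$ as $\omega\in Z(\fm)$. Since $f\mapsto H$ is $G$-equivariant, $\Omega H=\omega^+H$.

Write $\Omega$ as an element of $Z(\fm)$ plus products of an element of $\fu_P$ with an element of $\fu_{\bar P}$, and let it act by left derivatives. The space $\fu_P$ is contained in $\fk+\fu_{\bar P}$, and $\fu_{\bar P}$ acts on the values of $H$ by lowering the degree. So on $K$ the equation reads
\begin{equation}\label{triangular}
(\omega^+-\Omega_j)H_j=\sum_{i>j}D_{ji}H_i,\qquad D_{ji}\in U(\fk)\otimes\Hom(V_i,V_j).
\end{equation}
Here $\Omega_j$ is the diagonal action of $\omega$ on $C^\infty(M)\otimes V_j$.

Kostant's identity \cite{Ko} states that
$$\prod_\mu\bigl(\Omega_j-(\nu+\mu,\nu+\mu)\bigr)=0\quad\text{in }U(\fm)\otimes\End(V_j),$$
where $\mu$ runs over the weights of $V_j$ and the coefficients are read in $Z(\fm)$. It can be checked on Verma modules. Hence the product of $l_\mu$ over these weights is a multiple of $\omega^+-\Omega_j$. Descending induction on $j$ in \eqref{triangular} now gives $Bb^+H\in\mE_{n+1}\otimes V$. The same then holds for $Bb^+R\tilde f$.

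Finally, choose an inner product on $V$ with orthonormal basis $v_i$. Every $f\in\mS(X_P)$ equals $\sum_i\la\tilde f_i,v_i\ra$, where
$$f_i(x)=f(x)\,\la x^{-1}v_0,v_i\ra\,/\,\|x^{-1}v_0\|^2$$
is a Schwartz function. The lemma follows.
\end{proof}

Put $B_n(\nu)=\prod_{k=0}^{n-1}B(\nu+k\chi)$. By Lemma \ref{step}, $B_nR\mS(X_P)\subset\mE_n$. We have $l_\mu(\nu+s\chi)=l_\mu(\nu)+sc_\mu$ with $c_\mu=2(\chi,\chi-\mu)>0$. Therefore
$$z(\nu)=e^{(\nu,\nu)}\prod_{\mu\ne\chi}\sin\bigl(\pi l_\mu(\nu)/c_\mu\bigr)$$
is a regular element of $\mZ_M$, and $z/B_n\in\mZ_M$ for all $n$. For $f\in\mD_P$, the function $R(zf)=B_nR((z/B_n)f)$ lies in every $\mE_n$. This completes the proof of Proposition \ref{radon}.

\begin{Remark}\label{minimal}
Let $M=M_0$ and let $f\in\mS(X_P)$ be finite under $\theta(1,K_M)$ only. Then $\mZ_M$ acts on $f$ by convolution with Schwartz functions on $M$. All estimates above are continuous in $f\in\mS(X_P)$. So the proof shows that $R_{Q|P}(zf)$ is a Schwartz function with Mellin transforms $z(\sigma)J_{Q|P}(\sigma)f_{\sigma,v}$.
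\end{Remark}

\section{Normalizing factors}\label{sec:factors}

\begin{Prop}\label{factors}
There are units $r_\beta\in\mK_M$, for all $M$ and all reduced roots $\beta$ of $A_M$, such that
\begin{enumerate}
\item $r_\beta r_{-\beta}=j_\beta$;
\item $r_{-\beta}=\overline{r_\beta}$ on unitary data;
\item $r_{w\beta}(w\sigma)=r_\beta(\sigma)$ for $w\in W$.
\end{enumerate}
\end{Prop}

\subsection{$F$ non-archimedean}
We apply Langlands' factorization argument to cuspidal data. Let $(L,\sigma)$ be unitary and let $\alpha\mid\beta$. Denote by $L^1$ the common kernel of the unramified characters of $L$. Let $h_\alpha$ be the generator of $(L\cap L_\alpha^1)/L^1\simeq\mathbb Z$ on which $|\alpha|<1$. For unramified characters $\xi$ of $L$ we have $j_\alpha(\sigma\otimes\xi)=J(\xi(h_\alpha))$, where $J\ne0$ is a rational function that is non-negative on the unit circle.

By the Fej\'er--Riesz theorem, $J=|p/q|^2$ on the circle for unique coprime polynomials $p,q$ that have no zeros in the open unit disc and satisfy $p(0)>0$, $q(0)=1$. Put
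$$p_\alpha(\sigma\otimes\xi)=p(\xi(h_\alpha)),\qquad q_\alpha(\sigma\otimes\xi)=q(\xi(h_\alpha)).$$
By uniqueness, these functions do not depend on the unitary base point and are $W$-equivariant. Replacing $\alpha$ by $-\alpha$ inverts $h_\alpha$ and conjugates the coefficients of $p$ and $q$. So it conjugates $p_\alpha$ and $q_\alpha$ on unitary data.

The products $\prod_{\alpha\mid\beta}p_\alpha$ and $\prod_{\alpha\mid\beta}q_\alpha$ are invariant under $W_M$, so they belong to $\mZ_M$. They are regular, because $\xi(h_\alpha)$ is not constant on the unramified characters of $M$. Their quotient $r_\beta$ has the required properties.

\subsection{$F=\R$}\label{ss:real}
Let $\tau$ be a semisimple representation of $W_\R=\C^\times\cup\mathbf j\,\C^\times$. Write $\tau(\zeta)=\zeta^x\bar\zeta^{x'}$ for $\zeta\in\C^\times$, with commuting semisimple operators $x,x'$. Put
$$y=e^{\pi ix}\tau(\mathbf j),\qquad g(a)=(2\pi)^{-a}e^{-\pi ia/2}\Gamma(a).$$
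Then $y^2=e^{2\pi ix}$.

\begin{Lem}\label{gamma}
One has $\gamma(0,\tau,\psi)^{-1}=\det g(x)\cdot\det(1+y)$.
\end{Lem}

\begin{proof}
We may assume that $\tau$ is irreducible. If $\tau=\operatorname{sgn}^\epsilon|\cdot|^a$, then $y=(-1)^\epsilon e^{\pi ia}$. Both sides equal $(2\pi)^{-a}\Gamma(a)$ times $2\cos(\pi a/2)$ for $\epsilon=0$, and times $-2i\sin(\pi a/2)$ for $\epsilon=1$.

If $\tau$ is induced from $\zeta^a\bar\zeta^b$ with $a-b=k>0$, then $y$ has trace zero and $\det(1+y)=1-e^{2\pi ib}$. By the reflection formula, both sides equal $i^{-k-1}(2\pi)^{1-a-b}\Gamma(a)/\Gamma(1-b)$.
\end{proof}

Let $\hat\fu_\beta$ be the sum of the root spaces of the dual Lie algebra for the coroots $\alpha^\vee$, where $\alpha\mid\beta$ runs over absolute roots. The Langlands parameter of $\sigma$ defines a representation $\tau_\beta$ of $W_\R$ on $\hat\fu_\beta$. We have $\tau_{-\beta}=\tau_\beta^\vee$. The eigenvalues of $x$ for $\tau_\beta$ are the numbers $\la\nu,\alpha^\vee\ra$, where $\nu$ is the infinitesimal character of $\sigma$. Put
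$$\gamma_\beta=\gamma(0,\tau_\beta,\psi),\qquad\eta_\beta=\det\tau_\beta(\mathbf j)=\pm1.$$
Then $\gamma(0,\tau_\beta,\psi^{-1})=\eta_\beta\gamma_\beta$ and $\eta_{-\beta}=\eta_\beta$.

Harish-Chandra's formula for the Plancherel density, in the form proved by Arthur \cite[\S3]{A2}, is
\begin{equation}\label{plancherel}
j_\beta=c_\beta\frac{L(0,\tau_\beta)L(0,\tau_\beta^\vee)}{L(1,\tau_\beta)L(1,\tau_\beta^\vee)}
=\frac{c_\beta}{\gamma(0,\tau_\beta,\psi)\,\gamma(0,\tau_\beta^\vee,\psi^{-1})}.
\end{equation}
The constant $c_\beta>0$ depends only on the measures. It is the product of the constants $c_\alpha$ for the reduced roots $\alpha\mid\beta$ of $A_0$.

\begin{Lem}\label{gamma:unit}
The functions $\gamma_\beta$ and $\eta_\beta$ are units of $\mK_M$.
\end{Lem}

\begin{proof}
We have $\gamma(0,\tau^\vee,\psi^{-1})=\gamma(1,\tau,\psi)^{-1}$. Twisting $\tau$ by $|\cdot|$ replaces $(x,y)$ by $(x+1,-y)$. So \eqref{plancherel} and Lemma \ref{gamma} give
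$$j_\beta=c_\beta\,\frac{(2\pi i)^{\dim\tau_\beta}\det(1+y)^2}{\det x\cdot\det(1-e^{2\pi ix})}.$$
The denominator lies in $\mA_M$, and $j_\beta\in\mK_M$ by Proposition \ref{radon}. Hence $\det(1+y)^2\in\mK_M$.

Let $\chi$ be the sum of the absolute roots $\alpha\mid\beta$; it is a rational character of $M$. Let $h$ act on the root space of $\alpha^\vee$ by the positive integer $\la\chi,\alpha^\vee\ra$. It commutes with $\tau_\beta$. Twisting $\sigma$ by $|\chi|^s$ replaces $y$ by $t^hy$, where $t=e^{\pi is}$. Consider the polynomials
$$p_\pm(t)=\det(1\pm t^hy),\qquad p_\pm(0)=1.$$

Since $\mK_M$ is stable under twists, $p_+(t)^2\in\mK_M$ for every $t\in\C^\times$. By interpolation, the coefficients of $p_+^2$ lie in $\mK_M$. A power series with constant term $1$ has a unique square root with constant term $1$, and its coefficients are polynomials in those of the series. Thus $p_+\in\mK_M[t]$.

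The polynomial $p_+p_-=\det(1-t^{2h}e^{2\pi ix})$ has coefficients in $\mA_M$. Dividing by $p_+$ in $\mK_M[[t]]$, we get $p_-\in\mK_M[t]$. The product $p_+(1)p_-(1)$ is a regular element of $\mA_M$, so $p_+(1)=\det(1+y)$ is a unit. The function $\det g(x)^{-1}$ is also a regular element of $\mA_M$. By Lemma \ref{gamma}, $\gamma_\beta$ is a unit.

The leading coefficient of $p_+$ is $\det y=\eta_\beta\det e^{\pi ix}$. Hence $\eta_\beta\in\mK_M$, and $\eta_\beta^2=1$.
\end{proof}

For an element $\eta$ with $\eta^2=1$, put
$$\sqrt\eta=\tfrac{1+i}2+\tfrac{1-i}2\,\eta.$$
Define $r_\beta=c_\beta^{1/2}\sqrt{\eta_\beta}\,\gamma_\beta^{-1}$. Property (1) of Proposition \ref{factors} is \eqref{plancherel}. Property (2) follows from $\overline{\sqrt\eta}=\eta\sqrt\eta$ and from $\overline{\gamma_\beta}=\eta_\beta\gamma_{-\beta}$ on unitary data. Property (3) holds because $\tau_{w\beta}(w\sigma)\simeq\tau_\beta(\sigma)$. The proposition is proved.

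\section{Generalized Fourier transforms}\label{sec:GFT}

For $P,Q\in\mP(M)$ put
$$N_{Q|P}=J_{Q|P}\prod_{\beta\in\Sigma(P)\cap\Sigma(\bar Q)}r_\beta^{-1}.$$
For $n\in N_G(A_0)$ put $L_nf(x)=f(n^{-1}x)$ and $n\pi(m)=\pi(n^{-1}mn)$. Then $(L_nf)_{n\pi,v}=L_nf_{\pi,v}$. If $n\in\widetilde W$, the map $L_n:L^2(X_P)\to L^2(X_{nPn^{-1}})$ is unitary and takes $\mD_P$ onto $\mD_{nPn^{-1}}$.

\begin{Prop}\label{unitary}
The family $N_{Q|P}$ is the symbol of a unitary isomorphism $\mF_{Q|P}$. For $n\in\widetilde W$ one has
$$\mF_{P''|P'}\mF_{P'|P}=\mF_{P''|P},\qquad L_n\mF_{Q|P}=\mF_{nQn^{-1}|nPn^{-1}}L_n.$$
\end{Prop}

\begin{proof}
Both identities hold for symbols, by \eqref{product} and Proposition \ref{factors}. So it suffices to treat adjacent $P,Q$, separated by $\beta\in\Sigma(P)$. The families $N_{Q|P}$ and $N_{P|Q}$ are mutually inverse. They have denominators by Propositions \ref{radon} and \ref{factors}.

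Let $z$ be the product of the elements given by Proposition \ref{radon} for the two Radon transforms and of denominators of $r_{\pm\beta}^{-1}$. For $f\in z\mD_P$ and $f'\in z\mD_Q$, formula \eqref{adjoint} and Lemma \ref{symbols}(3) give
$$\la R_{Q|P}r_\beta^{-1}f,f'\ra=\la r_\beta^{-1}f,R_{P|Q}f'\ra=\la f,r_{-\beta}^{-1}R_{P|Q}f'\ra.$$
Now apply Lemma \ref{symbols}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
We have to remove the cocycle in \eqref{tits}. For a reduced root $\beta$ of $A_M$, the sum of the coroots $\alpha^\vee$ over $\alpha\in R$ with $\alpha\mid\beta$ is defined over $F$. It is fixed by the reflections of $R$ that belong to $M$, so it is a cocharacter of $A_M$. Let $\varepsilon_\beta\in A_M$ be its value at $-1$. Then $\varepsilon_{-\beta}=\varepsilon_\beta$ and $\varepsilon_\beta^2=1$. The operator $s_\beta=\sqrt{\theta(1,\varepsilon_\beta)}$ is unitary, and its symbol is a unit of $\mK_M$.

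For $w\in W(P,Q)$ let $\Sigma(w)=\{\beta\in\Sigma(P):w\beta\notin\Sigma(Q)\}$. Define
\begin{equation}\label{def:Phi}
\Phi^0_w=L_{n_w}\circ\mF_{w^{-1}Qw|P}\circ\prod_{\beta\in\Sigma(w)}s_\beta.
\end{equation}
This operator is unitary, and it satisfies (F1) by Lemma \ref{symbols}(1).

Let $w'\in W(Q,Q')$, and let $\varepsilon$ be the product of $\varepsilon_\beta$ over $\beta\in\Sigma(w)\setminus\Sigma(w'w)$. The positive roots of $M_P$ remain positive under $w$, so \eqref{tits} reads $n_{w'}n_w=n_{w'w}\varepsilon$. In particular $(m^{w'})^w=m^{w'w}$. In the composition $\Phi^0_{w'}\Phi^0_w$, each of these roots $\beta$ also contributes the factor $s_\beta s_{-\beta}=\theta(1,\varepsilon_\beta)$. By Proposition \ref{unitary},
$$\Phi^0_{w'}\Phi^0_w=\Phi^0_{w'w}\,\theta(1,\varepsilon)^2=\Phi^0_{w'w}.$$

Finally, $\mS^0(X_P)$ contains $z\mD_P$ for a regular $z$, namely a product of finitely many denominators. So (F3) follows from Proposition \ref{dense}.
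\end{proof}

From now on, if $\mathbf A$ has symbol $A$, we call $L_{n_w}A(\pi):I_P(\pi)\to I_Q(w\pi)$ the symbol of $L_{n_w}\mathbf A$. Here $w\pi=n_w\pi$.

\section{Quasi-split groups}\label{sec:qs}

\subsection{Jacquet integrals}
In this subsection $G$ is still arbitrary. Let $P$ be standard, and let $X_P^\circ=MU_{\bar P}$ be the open cell of $X_P$.

The character $\Psi$ is non-trivial on the stabilizer in $U^{op}$ of every point outside $X_P^\circ$. For non-archimedean $F$, it follows that the $\Psi$-average of any $f\in\mS(X_P)$ over a large compact open subgroup of $U^{op}$ is supported in $X_P^\circ$. This is Rodier's argument, see \cite[\S1]{CS}. Consequently $\mW$ identifies the coinvariants $\mS(X_P)_{U^{op},\Psi}$ with the compactly induced representation
$$\mV_P=\operatorname{ind}_{U^{op}\cap M}^M\Psi^{-1}.$$

For an irreducible representation $\sigma$ of $M_0$, consider the Jacquet integral
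$$\Lambda_\sigma:I_{P_0}(\sigma)\to\sigma,\qquad\Lambda_\sigma(h)=\int_{U^{op}}h(u)\Psi^{-1}(u)\,du.$$
It converges for sufficiently dominant $\sigma$, has an entire continuation, and is never the zero map; see \cite{CS} and \cite[15.4]{Wal}. For $F=\R$, van den Ban proved that on every vertical strip of twists of $\sigma$ it is bounded by a $C^r$-norm of $h|_K$ times a polynomial in the twist \cite[\S14]{vdB}.

\begin{Lem}\label{jacquet}
Let $f\in\mS(X_{P_0})$ be finite under $\theta(1,K_{M_0})$. Then $\mW f\in\mS(M_0)$, and $\sigma(\mW f)v=\Lambda_\sigma(f_{\sigma,v})$ for all $\sigma$ and $v$.
\end{Lem}

\begin{proof}
For sufficiently dominant $\sigma$, the identity follows from \eqref{estimate}, which holds for any parabolic subgroup. For non-archimedean $F$, the function $\mW f$ has compact support and we are done. For $F=\R$, the right side is entire and rapidly decreasing on vertical strips. Mellin inversion and a shift of contour give both assertions.
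\end{proof}

\subsection{The Whittaker map}
For the rest of this section $G$ is quasi-split. Up to isomorphism, every $\pi_\sigma$ is induced from a standard parabolic subgroup of $M$, and we consider only such $\pi_\sigma$.

By heredity and multiplicity one (see \cite{CS,Sh1,Wal}), $\pi_\sigma$ has a $\Psi$-Whittaker functional exactly when $\sigma$ is $\Psi$-generic. This means that $e_P(\sigma)=1$. For such $\sigma$, the spaces of Whittaker functionals on $\pi_\sigma$ and on $I_P(\pi_\sigma)$ are one-dimensional. They are spanned by the Jacquet integrals $\lambda_\sigma$ and
$$\Lambda_\sigma(h)=\int_{U_{\bar P}}\lambda_\sigma(h(u))\Psi^{-1}(u)\,du.$$
These depend holomorphically on $\sigma$, and polynomially if $F$ is non-archimedean. For $F=\R$, the functional $\Lambda_\sigma$ is the one defined above. For $w\in W(P,Q)$ we have $w\pi_\sigma=\pi_{w\sigma}$, and we take $\lambda_{w\sigma}=\lambda_\sigma$.

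\begin{Lem}\label{separation}
Let $\phi\in\mS(M)$ and $\varphi(m)=\int_{U^{op}\cap M}\phi(u^{-1}m)\Psi^{-1}(u)\,du$. If $\lambda_\sigma\circ\pi_\sigma(\phi)=0$ for all $\Psi$-generic $\sigma$, then $\varphi=0$.
\end{Lem}

\begin{proof}
The map $\phi\mapsto\varphi$ takes $\mS(M)$ continuously to $L^2((U^{op}\cap M)\backslash M,\Psi^{-1})$. Decompose this space into irreducible representations. By the Gelfand--Kostyuchenko theorem \cite[\S1]{Be2}, almost every component of the map has the form $\phi\mapsto\lambda\circ\pi(\phi)$. Here $\lambda$ is a Whittaker functional on the smooth vectors of an irreducible unitary representation $\pi$. These smooth vectors form a quotient of some $\pi_\sigma$, and $\lambda$ pulls back to a multiple of $\lambda_\sigma$. So almost all components of $\varphi$ vanish.
\end{proof}

\begin{Prop}\label{criterion}
Let $w\in W(P,Q)$, $f\in\mS(X_P)$ and $f'\in\mS(X_Q)$. Then $\mW f'=w\cdot\mW f$ if and only if
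$$\Lambda_{w\sigma}(f'_{w\pi,v})=\Lambda_\sigma(f_{\pi,v})$$
for all $\Psi$-generic $\sigma$ and all $v\in\pi=\pi_\sigma$. In particular $\mW\circ(1-e_P)=0$.
\end{Prop}

\begin{proof}
For non-archimedean $F$ we have
$$\Lambda_\sigma(f_{\pi,v})=\int_{(U^{op}\cap M)\backslash M}\mW f(m)\,\lambda_\sigma(\pi(m)v)\,dm.$$
Indeed, both sides factor through the coinvariants, and they agree when $f$ is supported in $X_P^\circ$. Now apply Lemma \ref{separation}.

Let $F=\R$, so that $T=M_0$ is a torus. Regard $v$ as a function on $K_M$. For a function $\varphi$ on $M$ put
$$\mH_v\varphi(t)=\delta_{P_0\cap M}^{1/2}(t)\int_{K_M}\int_{U_0\cap M}\varphi(tuk)v(k)\,du\,dk,\qquad t\in T,$$
where $dm=dt\,du\,dk$. Define $f_v\in\mS(X_{P_0})$ by $(f_v)^g=\mH_v(f^g)$. By the Iwasawa decomposition, the Mellin transform of $f_v$ at $\sigma$ is $f_{\pi,v}\in I_{P_0}(\sigma)$. By \eqref{estimate} for $P_0$ and Fubini's theorem, $\mW f_v=\mH_v\mW f$.

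Lemma \ref{jacquet} now shows that $\mH_v\mW f$ is a Schwartz function on $T$ with Mellin transform $\Lambda_\sigma(f_{\pi,v})$. The same applies to $f'$. So the identities in the proposition hold if and only if
$$\Delta=\mW f-w^{-1}\cdot\mW f'$$
satisfies $\mH_v\Delta=0$ for all $v$.

It remains to see that this forces $\Delta=0$. Let $\epsilon\in C_c^\infty(M/M^1)$. By \eqref{estimate}, the function $\epsilon\int_{U_{\bar P}}f^u\Psi^{-1}(u)\,du$ lies in $\mS(M)$, and similarly for $f'$. So $\epsilon\Delta$ comes from some $\phi\in\mS(M)$ as in Lemma \ref{separation}. The preceding computation, applied with $G=P=M$, shows that $\lambda_\sigma(\pi(\phi)v)$ is the Mellin transform of $\mH_v(\epsilon\Delta)=\epsilon\mH_v\Delta=0$. Hence $\epsilon\Delta=0$ for all $\epsilon$.
\end{proof}

\subsection{Normalization}

\begin{Prop}\label{normalize}
For $w\in W(P,Q)$ there are a constant $\kappa_w>0$, depending only on $w\in W$, and a unitary operator $u_w$ with symbol in $\mK_M$, with the following properties. The operator $u_w$ is the identity on $(1-e_P)L^2(X_P)$. The symbol $A_w$ of
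$$\Phi_w=\kappa_w\Phi^0_wu_w$$
satisfies $\Lambda_{w\sigma}\circ A_w(\pi_\sigma)=\Lambda_\sigma$ for $\Psi$-generic $\sigma$.
\end{Prop}

\begin{proof}[Proof for non-archimedean $F$]
We use the isomorphism $e_P\mZ_M\simeq\End_M(\mV_P)$ of Bushnell and Henniart \cite[\S4]{BH}. It can be seen as follows. An endomorphism acts by a scalar on the line of invariant pairings $\mV_P\times\pi_\sigma\to\C$. This scalar is polynomial in $\sigma$ and depends only on the class of $\pi_\sigma$. So it comes from a unique element of $e_P\mZ_M$, which equals the endomorphism by Lemma \ref{separation}.

Choose a regular $z$ with $\Phi^0_w(z\mD_P)\subset\mD_Q$. The $G$-map $\Phi^0_wz$ descends to coinvariants. By (F1), there is $a\in e_P\mZ_M$ such that
$$\mW(\Phi^0_wzf)=w\cdot(a\mW f),\qquad f\in\mD_P.$$

For $h\in\mS(X_P^\circ)$, Fubini's theorem gives
$$\int_{U^{op}}\la\theta(u,1)h,h\ra\Psi^{-1}(u)\,du=\int_{(U^{op}\cap M)\backslash M}|\mW h(m)|^2dm.$$
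Replace $f$ by its $\Psi$-average over a large compact open subgroup. This does not change $\mW f$, and now both $zf$ and $\Phi^0_wzf$ are supported in the open cells. Since $\Phi^0_w$ is unitary and commutes with $G$, we get $\|a\varphi\|=\|z\varphi\|$ for all $\varphi\in\mV_P$. Hence $a^*a=e_Pz^*z$, where $*$ is the involution of $\mZ_M$ that conjugates values on unitary data.

Put $a'=a+(1-e_P)z$. Then $a'^*a'=z^*z$, so $a'$ is regular. The unit $u_w=z/a'$ of $\mK_M$ has absolute value one on unitary data, and it equals $1$ where $e_P=0$. Take $\kappa_w=1$. Then
$$\mW(\Phi_wa'f)=\mW(\Phi^0_wzf)=w\cdot\mW(a'f)$$
for all $f$. Mellin transforms span $I_P(\pi)$, so Proposition \ref{criterion} gives the assertion.
\end{proof}

\begin{proof}[Proof for $F=\R$]
Let $\tau_w$ be the sum of $\tau_\alpha$ over the roots $\alpha\in\Sigma(P_0)$ with $w\alpha<0$. Shahidi's formula for the local coefficient of a principal series is
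$$\Lambda_{w\sigma}\circ L_{n_w}\circ J_{w^{-1}P_0w|P_0}(\sigma)=C_w\,\gamma(0,\tau_w,\psi^{-1})^{-1}\Lambda_\sigma,$$
with a constant $C_w\ne0$ independent of $\sigma$. See \cite[Theorem 3.1]{Sh2}, and also \cite[\S2]{AGIKMS}.

For $w\in W(P,Q)$, the intertwining operator in this formula is $J_{w^{-1}Qw|P}(\pi_\sigma)$, and $\tau_w=\bigoplus_{\beta\in\Sigma(w)}\tau_\beta$. By \eqref{def:Phi} and the definition of $r_\beta$, the composition of $\Lambda_{w\sigma}$ with the symbol of $\Phi^0_w$ is
$$C_w\prod_{\beta\in\Sigma(w)}\bigl(c_\beta^{-1/2}s_\beta\sqrt{\eta_\beta}\bigr)\cdot\Lambda_\sigma.$$
The scalar in front is a unit of $\mK_M$. Its absolute value is the constant $|C_w|\prod c_\alpha^{-1/2}$, where the product is over the roots $\alpha$ that occur in $\tau_w$. This constant depends only on $w$. Write the inverse of the scalar as $\kappa_wu_w$ with $\kappa_w>0$ and $|u_w|=1$.
\end{proof}

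\begin{proof}[Proof of Theorem \ref{main}(2)]
The operators $\Phi_w$ of Proposition \ref{normalize} satisfy (F1) and (F3). We first prove the characterization.

Consider pairs $(f,f')\in e_P\mS(X_P)\times e_Q\mS(X_Q)$. Those that satisfy \eqref{graph} form a closed $K\times K_M$-stable subspace, and so do those with $f'=\Phi_wf$. We may therefore assume that $f\in\mD_P$ and $f'\in\mD_Q$.

By Propositions \ref{criterion} and \ref{normalize}, condition \eqref{graph} says that $\Lambda_{w\sigma}$ vanishes on all $G$-translates of
$$f'_{w\pi,v}-A_w(\pi)f_{\pi,v}$$
for $\Psi$-generic $\sigma$ in general position. For such $\sigma$ the representation $I_Q(w\pi)$ is irreducible, so the condition says that this difference is zero. For $\sigma$ that are not $\Psi$-generic, both terms vanish. By Lemma \ref{symbols}(1), condition \eqref{graph} is thus equivalent to $f'=\Phi_wf$.

By (F1) we have $\Phi_we_P=e_Q\Phi_w$. Together with $\mW\circ(1-e_P)=0$, the characterization gives (F4).

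On $(1-e_P)L^2(X_P)$, property (F2) holds because $\Phi_w=\Phi^0_w$ there. For $f$ in a dense subspace of $e_PL^2(X_P)$, the functions $f$, $\Phi_wf$ and $\Phi_{w'}\Phi_wf$ are all Schwartz. The first and the last satisfy \eqref{graph} for $w'w$. So $\Phi_{w'}\Phi_wf=\Phi_{w'w}f$, and (F2) follows.

For $P=P_0$, property (F2) shows that $w\mapsto\kappa_w$ is a homomorphism from the finite group $W$ to $\R_{>0}$. Hence $\kappa_w=1$ for all $w$, and the operators $\Phi_w$ are unitary for every $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $\Phi'_w$ be any $\Psi$-normalized family, and let $f$ lie in its space $\mS^0(X_P)$. The pair $(e_Pf,\Phi'_we_Pf)$ satisfies \eqref{graph}. By part (2) and density, $\Phi'_w=\Phi_w$ on $e_PL^2(X_P)$. This proves uniqueness for $e_P=1$. The case $P=G$ is trivial.

Conversely, the cardinality $|\Sigma(w)|$ is additive modulo $2$ under composition. Hence the operators
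$$\Phi_w\circ\bigl(e_P+(-1)^{|\Sigma(w)|}(1-e_P)\bigr)$$
also form a $\Psi$-normalized family. If $P\ne G$, a parabolic subgroup adjacent to $P$ gives some $w$ with $|\Sigma(w)|=1$. If moreover $e_P\ne1$, the two families differ.
\end{proof}

\section{Groups that are not quasi-split}\label{sec:nqs}

In this section $P=P_0$, $M=M_0$, and $G$ is as in Theorem \ref{main}(4). In the Tits index of $G$, some distinguished vertex is adjacent to a vertex that is not distinguished. So there is a simple root $\alpha$ whose root groups $U^+$ and $U$, for $\alpha$ and $-\alpha$, generate a group $G_\alpha$ of rank one that is not quasi-split.

Let $n$ be any representative of the reflection in $\alpha$, and put $\iota(m)=n^{-1}mn$. Let $\Gamma$ be the space of pairs $(f,f')$ in $\mS(X_P)$ such that
$$\mW(\theta(g,1)f')=\mW(\theta(g,1)f)\circ\iota\qquad\text{for all }g\in G.$$
Theorem \ref{main}(4) is a consequence of the following statement.

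\begin{Prop}\label{not:dense}
The first projection of $\Gamma$ is not dense in $L^2(X_P)$.
\end{Prop}

\subsection{A symmetry of the Bruhat decomposition}
For $u\in U\setminus\{1\}$, define $\mu(u)\in nM$ by $u\in U^+\mu(u)U^+$. The map $\mu$ commutes with conjugation by $M$. It is proper, since $A_0$ acts cocompactly on $U\setminus\{1\}$.

\begin{Lem}\label{symmetry}
Suppose that the first projection of $\Gamma$ is dense. Then for all $h\in M$ and $u\in U\setminus\{1\}$ there is $u'\in U\setminus\{1\}$ such that
\begin{equation}\label{star}
\mu(u')=\iota(h)^{-1}h\,\mu(u),\qquad\ell(u')=\ell(huh^{-1}).
\end{equation}
\end{Lem}

\begin{proof}
Write $J$ for $J_{n^{-1}Pn|P}$ and $R$ for $R_{n^{-1}Pn|P}$.

\emph{Step 1.} The space $\Gamma$ is closed and stable under $G\times M$. By density, on each orbit of unramified twists there is a $K_M$-finite pair $(f,f')\in\Gamma$ such that $f_{\sigma,v}\ne0$ for some $v$ and for $\sigma$ in general position.

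Consider the closed submodule of $I_P(\sigma)\oplus I_P(n\sigma)$ generated by $(f_{\sigma,v},f'_{n\sigma,v})$. By Lemma \ref{jacquet}, it is killed by $(\Lambda_\sigma,-\Lambda_{n\sigma})$. It is non-zero and contains neither of the two irreducible summands. So it is the graph of a multiple of $L_nJ(\sigma)$. Hence
\begin{equation}\label{scalar}
\Lambda_{n\sigma}\circ L_nJ(\sigma)=c(\sigma)\Lambda_\sigma
\end{equation}
with a scalar $c(\sigma)$, for all $\sigma$ in general position.

\emph{Step 2.} Now let $f\in C_c^\infty(X_P^\circ)$ be finite under $\theta(1,K_M)$. Then $\varphi=\mW f$ is an arbitrary $K_M$-finite element of $C_c^\infty(M)$.

For $y\in U\setminus\{1\}$ write $yn^{-1}\in U^+bu$ with $b\in M$ and $u\in U$. The map $y\mapsto u$ is an analytic automorphism of $U\setminus\{1\}$, and $b^{-1}=\mu(u)n$. Substituting this into the integral for $R$, we get
$$\mW(L_nRf)=(\mT\varphi)\circ\iota,\qquad\mT\varphi(m)=\int_{U\setminus\{1\}}\varphi(\mu(u)nm)\Psi(u)\,d\omega(u).$$
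Here $d\omega(u)=\delta_P^{1/2}(b)\,dy$ is a smooth positive measure.

The split torus of the adjoint group acts on $U$ by conjugation. This action multiplies $\omega$ by a constant, $\mu$ by a central element of $M$, and $\ell$ by an arbitrary $t\in F^\times$.

The function $\mT\varphi$ has moderate growth and is supported within bounded distance of the coroot direction of $\alpha$. Moving in that direction amounts to integrating test functions from a bounded set against $\psi(t\ell(u))$. So $\mT\varphi$ decreases rapidly at the end $|t|\to\infty$. Hence $\sigma(\mT\varphi)$ converges absolutely on a half-space of twists.

Take $z$ as in Remark \ref{minimal}. By Fubini's theorem, $\mW(L_nRzf)=(z\mT\varphi)\circ\iota$. Lemma \ref{jacquet} and \eqref{scalar} now give
$$\sigma(\mT\varphi)=c(\sigma)\sigma(\varphi)$$
on that half-space. Therefore $\mT$ commutes with left translations. This means that the push-forward of $\Psi\omega$ under $u\mapsto\mu(u)n$ is invariant under conjugation by $M$.

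\emph{Step 3.} Using the torus action of Step 2, we obtain the same invariance for $\psi(t\ell)\omega$ with any $t\in F^\times$. By continuity it also holds for $t=0$. By Fourier inversion in $t$, the push-forward of $\omega$ under
$$u\mapsto(\mu(u)n,\ell(u))\in M\times F$$
is invariant under conjugation by $M$. The support of this measure is the image of the map, since the map is proper. So the image is invariant.

The element $huh^{-1}$ is sent to $(h\mu(u)n\,\iota(h)^{-1},\ell(huh^{-1}))$. Conjugating by $\iota(h)^{-1}$ gives \eqref{star}.
\end{proof}

\subsection{Groups of rank one}
Up to central isogeny, $G_\alpha$ is the restriction of scalars of an absolutely almost simple group $G'$ over a local field $F'$. By the classification \cite{Ti}, we may take $G'$ from the following list.
\begin{itemize}
\item[(a)] $SL_2(D)$, where $D\ne F'$ is a central division algebra.
\item[(b)] The special isometry group of an $\epsilon$-hermitian space $D\oplus V_0\oplus D$ of Witt index one, with $V_0$ anisotropic. There are three subcases:
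\begin{itemize}
\item[(b1)] $D=F'=\R$ and $\dim V_0\ge3$;
\item[(b2)] $D$ is a separable quadratic extension or a quaternion division algebra, and $\dim_DV_0\ge2$;
\item[(b3)] $D$ is a quaternion division algebra, the form is hermitian, and $\dim_DV_0\le1$.
\end{itemize}
\item[(c)] The real group of type $F_4$ and rank one.
\end{itemize}
In characteristic $2$, a skew-hermitian quaternionic form is to be replaced by a pseudo-quadratic form $q$ with values in $D/F'$.

Let $Z$ be the finite group of rational points of the center of $G'$. Passing to the adjoint group, we see that \eqref{star} holds in $G'$, with the first equation taken modulo $Z$. The \emph{fiber} of $u$ is the set of $u'$ with $\mu(u')\in Z\mu(u)$.

In each case we use a connected semisimple subgroup $H$ of the anisotropic kernel. We let $h$ run over the image of a small neighborhood of $1$ in the simply connected cover of $H$. Such elements lift to $M$ and are Zariski dense in $H$. Put $k=\iota(h)^{-1}h$. Then \eqref{star} has two consequences:
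\begin{itemize}
\item[(A)] multiplication by $k$ maps the image of $\mu$ into itself modulo $Z$;
\item[(B)] if $\iota$ is trivial on $H$ and $\ell$ vanishes on the fiber of $u$, then $\ell$ vanishes on the $H$-orbit of $u$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{not:dense}]
We show that (A) and (B) lead to a contradiction in every case.

\emph{Case} (a). Here $U=D$ and
$$\mu(x)=\begin{pmatrix}0&-x^{-1}\\x&0\end{pmatrix}.$$
Take $h=\diag(d,1)$ with $d\in SL_1(D)$ not central. Then $k=\diag(d,d'^{-1})$, where $d'$ is conjugate to $d$. By (A), the element $dx^{-1}d'^{-1}x$ is central for all $x\in D^\times$. So the image of $d'$ in $D^\times/F'^\times$ is central, which is false.

\emph{Case} (b). Write $*$ for the involution of $D$, and $x^*=\la x,\cdot\ra$ for $x\in V_0$. The elements of $U$ are
$$u(x,z)=\begin{pmatrix}1&0&0\\x&1&0\\-z&-x^*&1\end{pmatrix},\qquad z+\epsilon z^*=\la x,x\ra.$$
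In the pseudo-quadratic case the condition is $z\equiv q(x)\bmod F'$. Let $D_0$ be the set of $z$ allowed for $x=0$. By anisotropy, $x=0$ if and only if $z\in D_0$. We have $D_0\ne0$ in (b2) and (b3).

The element $\mu(u(x,z))$ is block antidiagonal. Its lower left entry is $-z$ and its middle block is
$$g(x,z)=1-xz^{-1}x^*.$$
For $x\ne0$, the operator $g(x,z)-1$ has image $xD$, and $g(x,z)x=xy$ with $y=-\epsilon z^{-1}z^*$. When $V_0\ne0$, we take $H$ to be the special isometry group of $V_0$. It is preserved by $\iota$, and $\ell$ is a non-zero $F$-linear form in $x$.

\emph{Subcases} (b1) \emph{and} (b2). We first show that $k=1$.

In (b1), the operator $g(x,z)$ is the reflection $r_x$. Since $k$ is close to $1$ and $\dim V_0\ge3$, property (A) gives $kr_x=r_{x'}$ for some $x'$. If $k\ne1$, the image of $k-1$ is the plane spanned by $x$ and $x'$. This is impossible for three independent vectors $x$.

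In (b2), apply (A) to $u(0,z)$. We find $\zeta\in Z$ and $x$ with $\zeta k=g(x,\zeta z)$. The right side has a non-zero fixed vector, and $k$ is close to $1$. So $\zeta=1$. Then $x=0$ and $k=1$.

Thus $\iota$ is trivial on $H$. Let $V_1$ be the largest $D$-subspace of $\ker\ell$; it is a hyperplane. Take $0\ne x\in V_1$. We can choose $z$ so that $\zeta g(x,z)-1$ has rank at least $2$ for every $\zeta\ne1$ in $Z$. This is automatic in (b1), and in characteristic $2$, where $Z=1$. In the remaining cases $y$ takes infinitely many values as $z$ varies, and we choose $y\notin Z$.

The fiber of $u(x,z)$ then consists of elements $u(x',z)$ with $x'\in xD\subset\ker\ell$. By (B), the group $H$ preserves $V_1$. This contradicts the irreducibility of its standard representation.

\emph{Subcase} (b3) \emph{with} $V_0=D$. Here $H=SL_1(D)$ and $Z\subset\{\pm1\}$. Applying (A) to $u(0,z)$ gives $k=\pm1$. So $\iota$ is trivial on $H$.

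Fix a separable quadratic subfield $E\subset D$, and choose $x\ne0$ with $\ell(xE)=0$. Choose $z\in E$ of trace $\la x,x\ra$ such that $y\notin F'$ and $y$ has non-zero trace. We have $g(x,z)=xyx^{-1}$. If $u(x',z')$ lies in the fiber of $u(x,z)$, then $x'yx'^{-1}=\zeta xyx^{-1}$ for some $\zeta\in Z$. Comparing traces gives $\zeta=1$, so $x'\in xE$. By (B), the form $\ell$ vanishes on $Hx$. But $Hx$ spans $D$.

\emph{Subcase} (b3) \emph{with} $V_0=0$. Here $U=D_0$ is the space of quaternions of trace zero, and $H=SL_1(D)$ acts on it by conjugation. By (A) we have $kD_0=D_0$. So $k$ is central, and $\iota$ is trivial on $H$. The fibers are the sets $\{\pm z\}$. By (B), the hyperplane $\ker\ell$ is $H$-stable, so $\ell$ is $H$-invariant. But $\mathfrak{sl}_2$ has no non-zero $SL_2$-invariant linear form, in any characteristic.

\emph{Case} (c). Here $M=H\times\R_{>0}$ with $H=Spin(7)$. The group $H$ acts on $U=\R^8\times\R^7$ by the spin and vector representations. The elements of $H$ that preserve the image of $\mu$ under multiplication form a closed normal subgroup. Its dimension is at most $15<\dim H$, so it is finite. By (A), $\iota$ is trivial on $H$.

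Every point of $U$ is fixed by a conjugate of the subgroup $S=SU(3)$. The fixed set of $S$ is $\Pi\times\R$, where $\Pi\subset\R^8$ is a plane. Since $H$ is transitive on planes, we may assume that $\ell(\Pi)=0$.

For $1\ne u\in\Pi\times\R$, the $H$-component $c(u)$ of $\mu(u)n$ centralizes $S$. So its image in $SO(7)$ lies in the center $U(1)$ of $U(3)$. The function $c$ is not constant. Otherwise $\mu(0,z)$ would commute with the stabilizer $G_2$ of a point $(x,0)$. But formula (b1), applied to the subgroup $Spin(8,1)$, shows that $\mu(0,z)$ determines the line $\R z$, and $G_2$ moves this line.

The set $(\Pi\times\R)\setminus\{1\}$ is connected. Hence there is $u=(x,z)$ in it with $x\ne0$ and with the image of $c(u)$ in $U(1)$ different from $\pm1$. The centralizer of $\mu(u)$ in $H$ then has Lie algebra $\mathfrak u(3)$, and $S$ is the only conjugate of $S$ that it contains. So $S$ fixes every point of the fiber of $u$, and $\ell$ vanishes on this fiber. By (B), the form $\ell$ vanishes on $Hx$, which spans $\R^8$.
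\end{proof}

This completes the proof of Theorem \ref{main}.

\end{document}
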